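\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{corollary}{\bf Corollary}
\newtheorem{rmk}{\bf Remark}
\newenvironment{remark}{\begin{rmk}\rm}{\end{rmk}}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\E}{{\bf E}}
\newcommand{\Prob}{{\bf P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Covering Density of the Simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the least density of a covering of $\R^d$ by translates of a
simplex is $d^{1+o(1)}$, whether or not the translates are required to form a
lattice. What is new is the lower bound, which is linear in $d$ and equals
$27/16$ for tetrahedra. The proof groups the translates by means of $d+1$
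congruent cones that partition space. Consequences are drawn for Cayley
digraphs and the postage stamp problem, and a conjecture is made about the
remaining logarithmic factor.
\end{abstract}

\section{Introduction}
How economically space can be covered by translates of a convex body is one of
the basic questions of discrete geometry (\cite{bmp}, \cite{rog64}). Rogers
\cite{rog57} showed that density $d\log d+d\log\log d+5d$ suffices for every
convex body in $\R^d$, $d\geq3$. Lower bounds for particular bodies are scarce.
The classical one is due to Coxeter, Few and Rogers \cite{cfr}, who proved that
the ball requires density at least $(e^{-3/2}-o(1))\,d$. Here we treat the
simplex, whose coverings also govern several extremal problems in graph theory
and additive number theory (\cite{df}, \cite{ffz}, \cite{wc}).

Let $T$ be a $d$-dimensional simplex and $A$ a locally finite subset of $\R^d$.
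The {\it density} of the arrangement $A+T$ is
$$\liminf_{r\to\infty}\ \frac{\#(A\cap[-r,r]^d)\,\vol(T)}{(2r)^d}.$$
Write $\theta_d$ for the infimum of the density over all $A$ with $A+T=\R^d$,
and $\theta_d^L$ for the infimum over lattices $A$ with this property. By affine
invariance neither depends on $T$, and $1\leq\theta_d\leq\theta_d^L$.

In the plane, $\theta_2^L=\theta_2=3/2$ (\cite{far}, \cite{jan}). For
tetrahedra, $25/18\leq\theta_3^L\leq125/63$ (\cite{df}, \cite{ffz}, \cite{fxz})
and $\theta_3\geq1.00122$ (\cite{lfz}). In dimension four,
$\theta_4^L\geq343/264$ (\cite{fxz}). In general dimension, the best lower
bound known to us is that of Xue and Zong \cite{xz},
$$\theta_d^L\geq1+2^{-(3d+7)}.$$
In the other direction there is the bound of Rogers for $\theta_d$, and
$\theta_d^L={\rm O}(d(\log d)^{1+\log_2e})$ by a theorem of Gritzmann
(\cite{gri}; see also \cite{df}). These results leave open whether the covering
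density of the simplex grows with the dimension at all and, if it does, with
what exponent. We answer both questions.

\begin{theorem}
For $d=1,2,\ldots$,
\begin{equation}\label{first}
\theta_d\geq\frac{d^{\,d}}{(d+1)^{d-1}}>\frac{d+1}{e}\,.
\end{equation}
Moreover, with $\gamma$ denoting Euler's constant,
\begin{equation}\label{second}
\liminf_{d\to\infty}\frac{\theta_d}{d}\geq e^{-\gamma}=0.561\ldots
\end{equation}
In particular, $\theta_d=d^{1+o(1)}$ and $\theta_d^L=d^{1+o(1)}$.
\end{theorem}

\noindent{\bf Remark} Inequality (\ref{first}) gives $\theta_3\geq27/16=1.6875$
and $\theta_4\geq256/125=2.048$. For every $d\geq3$ it improves the lower bounds
quoted above, including those that were proved only for lattices. It does not
determine $\theta_3$, and for large $d$ a factor of order $\log d$ still
separates it from the bound of Rogers.

\bigskip
The argument for Theorem 1 passes from a covering to $d+1$ much sparser
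arrangements of simplices and asks how much space these leave uncovered. The
trivial estimate for the uncovered part yields (\ref{first}). For
(\ref{second}) we need a sharp one, and most of our effort goes into it. Call
$A$ {\it periodic} if it is a non-empty finite union of cosets of a lattice of
full rank.

\begin{theorem}
For every $\eps>0$ there is a $c>0$, independent of $d$, with the following
property. A periodic arrangement of translates of a $d$-dimensional simplex with
density $u\leq cd$ leaves uncovered a proportion at least $e^{-(1+\eps)u}$ of
space.
\end{theorem}

If $N$ translates are placed independently and uniformly in a large torus, at
density $u$, the expected uncovered proportion is $(1-u/N)^N\leq e^{-u}$. So
Theorem 2 says that at densities $o(d)$, placing simplices at random is
asymptotically the best that can be done.

Our starting point is a device that Gao and Vitale \cite{gv} used to find the
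intrinsic volumes of the Brownian motion body. Suppose that $n$ vectors sum to
zero, span a space of dimension $n-1$, and are permuted cyclically by an
isometry. Omitting one vector at a time gives $n$ congruent cones that partition
the space. This allowed them to evaluate sums of solid angles within groups when
the single angles were out of reach. We use such a partition to control a sum of
$n$ distances, for which useful separate bounds are likewise unavailable. The way
in which we then produce an uncovered point is close to the argument by which
Bukh and Chao \cite{bc} found large empty boxes among points in a cube, and the
factor $1/e$ occurs in their bound as well.

Section 2 collects some standard facts and works out dimensions one and three.
Section 3 contains the partition argument in arbitrary dimension and the proof
of Theorem 2. In Section 4 we complete the proof of Theorem 1, give two
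applications, and state a conjecture.

\section{Preliminary Facts and Low Dimensions}
For a lower bound on $\theta_d$ it is enough to consider periodic coverings.
Indeed, given any covering, keep the translates that meet a large cube and
repeat them with that cube as period. The result is again a covering, and for
suitable large cubes its density exceeds the original one by as little as we
please.

From now on, then, $A$ is periodic, and $X$ is a random point uniformly
distributed in a fundamental cell of its period lattice. For any simplex $S$,
the proportion of space covered by $A+S$ is $\Prob(X\in A+S)$, and
\begin{equation}\label{mean}
\Prob(X\in A+S)\leq\E\,\#\{a\in A:\,X\in a+S\}=\mbox{density of }A+S.
\end{equation}
None of these quantities changes if a fixed vector is added to $X$.

We shall also need the correlation inequality of Harris \cite{har}, in the
following form (see \cite{epw}). A set $D\subset\R^n$ is {\it decreasing} if
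$y\in D$ and $y'\leq y$ imply $y'\in D$. Inequalities between vectors are always
meant coordinatewise.

\begin{proposition}
If the random vector $\xi\in\R^n$ has independent coordinates and
$D_1,D_2,\ldots$ are decreasing Borel sets, then
$$\Prob\Big(\xi\in\bigcap_jD_j\Big)\geq\prod_j\Prob(\xi\in D_j).$$
\end{proposition}

The usual statement concerns two sets. The countable case follows by induction
and a passage to the limit.

The two cases below need only (\ref{mean}), and they show the shape of the
general argument.

\bigskip
\noindent $\bf d=1$
\bigskip

Let $A+[-1,1]$ be a covering of density $\theta$, and let $R_1$ and $R_2$ be the
distances from $X$ to the nearest points of $A$ on its left and on its right.
Either distance may be close to $2$, but their {\it sum} is at most $2$. By
(\ref{mean}), $\Prob(R_i\leq r)\leq\theta r/2$, so that $\E R_i\geq1/\theta$.
Hence $\theta\geq1$, which is of course the true value.

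\bigskip
\noindent $\bf d=3$
\bigskip

Write a regular tetrahedron with center $0$ as
$T=\{v:\,f_i(v)\geq-1,\ 1\leq i\leq4\}$, where the linear forms $f_i$ sum to
zero. Joining $0$ to the facet $f_i=-1$ gives a smaller tetrahedron $T_i$, of
volume $\vol(T)/4$. Let $A+T$ be a covering of density $\theta$, and let $R_i$
be the least $r\geq0$ for which $X\in A+rT_i$.

The cones spanned by $T_1,\ldots,T_4$ fill space. So for each $a\in A$ there is
an $i$ with $f_i(X-a)\leq-R_i$, and therefore no translate $a+T$ meets the set
$$\{z:\ f_i(z-X)<R_i-1,\ 1\leq i\leq4\}.$$
This set is an inverted open tetrahedron unless $R_1+R_2+R_3+R_4\leq4$, so that
inequality must hold. By (\ref{mean}), $\Prob(R_i\leq r)\leq\theta r^3/4$. Thus
$$1\geq\frac14\sum_{i=1}^4\E R_i\geq
\int_0^{(4/\theta)^{1/3}}\Big(1-\frac{\theta r^3}{4}\Big)\,dr
=\frac34\Big(\frac4\theta\Big)^{1/3},$$
which says that $\theta\geq27/16$.

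\section{Arbitrary Dimension}
Put $n=d+1$ and $\one=(1,\ldots,1)\in\R^n$. For $y\in\R^n$, let $\bar y$ be the
average of the coordinates of $y$. We identify $\R^d$ with the hyperplane
$H=\{v\in\R^n:\,\bar v=0\}$ and take
$$T=\{v\in H:\ v_i\geq-1,\ 1\leq i\leq n\}.$$
The vertices of $T$ are $w_j=ne_j-\one$, $1\leq j\leq n$, and they sum to zero.
Let $C_i$ be the cone spanned by all of them except $w_i$. For $v\in H$ and any
real $m$,
$$v=\sum_{j=1}^n\frac{v_j-m}{n}\,w_j .$$
Taking $m=\min_jv_j$, as in \cite{gv}, we find that
$$C_i=\{v\in H:\ v_i=\min_jv_j\}.$$
So $C_1,\ldots,C_n$ cover $H$ and have no interior points in common. The cyclic
shift of coordinates preserves $T$ and permutes these cones cyclically. Hence
each of the simplices
$$T_i=T\cap C_i=\conv(\{0\}\cup\{w_j:\,j\neq i\})$$
has volume $\vol(T)/n$. Note that $rT_i=\{v\in C_i:\,-v_i\leq r\}$ for $r\geq0$.

Given a periodic set $A\subset H$ and a point $x\in H$, we group the points
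$a\in A$ according to the cone that contains $x-a$, and keep from each group only
the number
$$R_i(x)=\min\{a_i-x_i:\ a\in A,\ x-a\in C_i\}
=\min\{r\geq0:\ x\in A+rT_i\}.$$
The minimum exists because $A$ is periodic and $T_i$ is compact with non-empty
interior in $H$.

\begin{proposition}
If $A+T=H$, then $R_1(x)+\cdots+R_n(x)\leq n$ for every $x\in H$.
\end{proposition}

To see this, let $R=(R_1(x),\ldots,R_n(x))$ and consider the point
$$z=x+R-\bar R\,\one\in H.$$
It lies in $a+T$ for some $a\in A$, so that $a_i-z_i\leq1$ for all $i$. Choose
$i$ with $x-a\in C_i$. Then $a_i-x_i\geq R_i(x)$, and
$$1\geq a_i-z_i=(a_i-x_i)-R_i(x)+\bar R\geq\bar R.$$
This proves Proposition 2.

\bigskip
We turn to Theorem 2. By affine invariance we may work with the simplex $T$
above. Let $A+T$ be periodic with density $u$; it is no longer assumed to be a
covering. Put
$$q(t)=\Prob(X\notin A+tT)\quad(t\geq0),\qquad q(t)=1\quad(t<0).$$
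The function $q$ is non-increasing, and we want a lower bound for $q(1)$.

Proposition 1 cannot be applied inside $H$, where the coordinates are dependent.
We therefore move off $H$, which amounts to letting the size of the simplex
vary. For $x,a\in H$ and $y\in\R^n$,
$$x+y\geq a\quad\Longleftrightarrow\quad
\bar y\geq0\ \mbox{ and }\ x+(y-\bar y\,\one)\in a+\bar y\,T.$$
Let $\xi\in\R^n$ be any random vector independent of $X$. Conditioning on $\xi$
and using (\ref{mean}) and the comment following it, we get
\begin{eqnarray}
\Prob(X+\xi\geq a\mbox{ for no }a\in A)&=&\E\,q(\bar\xi),\label{void}\\
\sum_{a\in A}\Prob(X+\xi\geq a)&=&u\,\E\,[\max(\bar\xi,0)^d]
\ \leq\ u\,\E\,e^{d(\bar\xi-1)}.\label{count}
\end{eqnarray}

Now fix $\lambda\geq1$ and $0<\delta\leq1$. Let $W_1,\ldots,W_n$ be independent
exponential variables of mean one, independent of $X$, and take
$$\xi_i=1+\frac{\delta+\lambda(\log W_i+\gamma)}{d},\qquad1\leq i\leq n.$$
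Then $d(\bar\xi-1)=\delta+\lambda Y$, where
$Y=\frac1n\sum_i(\log W_i+\gamma)$. Two properties of this choice matter.

First, $Y$ is concentrated near zero. The product formula for the gamma
function, together with $t-\log(1+t)\leq t^2$ for $t\geq-1/2$, gives
$$\log\E\,e^{b(\log W_1+\gamma)}=\log\Gamma(1+b)+\gamma b
=\sum_{j=1}^\infty\Big(\frac bj-\log\Big(1+\frac bj\Big)\Big)\leq2b^2$$
for $b\geq-1/2$. Therefore
\begin{equation}\label{mgf}
\E\,e^{sY}\leq e^{2s^2/n},\qquad s\geq-n/2.
\end{equation}
Markov's inequality with $s=-n\delta/(4\lambda)$ yields
\begin{equation}\label{tail}
\Prob(\bar\xi<1)=\Prob(Y<-\delta/\lambda)\leq e^{-\kappa n},\qquad
\kappa=\frac{\delta^2}{8\lambda^2}.
\end{equation}

Second, the minimum of $k$ independent copies of $W_i$ is distributed as
$W_i/k$. So the coordinatewise minimum $\xi^{(k)}$ of $k$ independent copies of
$\xi$ is distributed as
$$\xi-\frac{\lambda\log k}{d}\,\one.$$

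For $a\in A$ and $x\in H$, put $p_a(x)=\Prob(x+\xi\geq a)$. Then
$p_a(x)^k=\Prob(x+\xi^{(k)}\geq a)$. Applying (\ref{count}) to $\xi^{(k)}$, and
then (\ref{mgf}) with $s=\lambda$, we obtain
\begin{equation}\label{powers}
\E\sum_{a\in A}p_a(X)^k\leq u\,k^{-\lambda}\,e^{\delta+2\lambda^2/n},
\qquad k=1,2,\ldots
\end{equation}
For fixed $x$ and $a$, the set of $y\in\R^n$ for which $x+y\geq a$ fails is
decreasing. By Proposition 1,
$$\Prob(x+\xi\geq a\mbox{ for no }a\in A)\geq\prod_{a\in A}(1-p_a(x))
=\exp\Big(-\sum_{k=1}^\infty\frac1k\sum_{a\in A}p_a(x)^k\Big).$$
Replace $x$ by $X$ and take expectations. By (\ref{void}), Jensen's inequality
and (\ref{powers}),
$$\E\,q(\bar\xi)\geq
\exp\big(-u\,\zeta(1+\lambda)\,e^{\delta+2\lambda^2/n}\big),$$
where $\zeta(1+\lambda)=\sum_kk^{-1-\lambda}$. On the other hand,
$\E\,q(\bar\xi)\leq q(1)+\Prob(\bar\xi<1)$, since $q$ is non-increasing and at
most 1. With (\ref{tail}), this gives
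\begin{equation}\label{main}
q(1)\geq\exp\big(-u\,\zeta(1+\lambda)\,e^{\delta+2\lambda^2/n}\big)
-e^{-\kappa n}.
\end{equation}

Only the choice of constants is left. We may assume $\eps\leq1$. Take $\lambda$
so large and $\delta$ so small that $\zeta(1+\lambda)e^{2\delta}\leq1+\eps/2$.
Next take $d_0\geq1$ such that
$$2\lambda^2/n\leq\delta\quad\mbox{and}\quad e^{-\kappa n/2}\leq\eps^2/4
\qquad\mbox{for all }d\geq d_0,$$
and put $c=\min\{\kappa/4,\ \eps/(2d_0)\}$. These constants depend only on
$\eps$. If $u\leq\eps/2$, then (\ref{mean}) already gives
$$q(1)\geq1-u\geq e^{-u/(1-u)}\geq e^{-(1+\eps)u}.$$
If $\eps/2<u\leq cd$, then $d>d_0$ and $(1+\eps)u\leq\kappa n/2$, so that
(\ref{main}) gives
$$e^{(1+\eps)u}\,q(1)\geq e^{\eps u/2}-e^{-\kappa n/2}
\geq1+\frac{\eps^2}{4}-\frac{\eps^2}{4}=1.$$
Theorem 2 is proved.

\begin{remark}
Both arguments use the fact that the $d+1$ facets of a simplex can be moved
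independently without changing its shape. Some special property is needed, since
for the cube, which tiles space, both theorems fail.
\end{remark}

\section{Proof of Theorem 1, Applications, and a Conjecture}
Let $A+T=H$ be a periodic covering of density $\theta$. By Proposition 2, there
is an $i$ with
\begin{equation}\label{one}
\E R_i(X)\leq1.
\end{equation}
Now $\Prob(R_i(X)>r)$ is the proportion of space left uncovered by $A+rT_i$.
This is again an arrangement of translates of a simplex, but its density is only
$\theta r^d/n$. By (\ref{mean}) and (\ref{one}),
$$1\geq\int_0^{(n/\theta)^{1/d}}\Big(1-\frac{\theta r^d}{n}\Big)\,dr
=\frac dn\Big(\frac n\theta\Big)^{1/d}.$$
Thus $\theta\geq n(d/n)^d$. Since $(1+1/d)^d<e$, this proves (\ref{first}).

For (\ref{second}), fix $\eps>0$, let $c$ be as in Theorem 2, and define $r_0$
by $(1+\eps)\theta r_0^d=n$. Theorem 2, applied to $A+rT_i$, shows that
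$$\Prob(R_i(X)>r)\geq e^{-(r/r_0)^d}\qquad\mbox{whenever }0<(r/r_0)^d\leq cd.$$
In other words, $(R_i(X)/r_0)^d$ is stochastically at least as large as
$\min(W,cd)$, where $W$ is exponential of mean one. By (\ref{one}) and Jensen's
inequality,
$$1\geq r_0\,\E\,[\min(W,cd)^{1/d}]
\geq r_0\exp\Big(\frac1d\,\E\log\min(W,cd)\Big),$$
that is,
$$\theta\geq\frac{n}{1+\eps}\,\exp\big(\E\log\min(W,cd)\big).$$
The right side does not depend on the covering, so it is a lower bound for
$\theta_d$. As $d\to\infty$, the expectation in it increases to
$\E\log W=-\gamma$. Letting $\eps\to0$ gives (\ref{second}). The last assertion
of Theorem 1 follows from the upper bounds of Rogers and Gritzmann quoted in the
introduction.

\bigskip
Our first application is to the degree--diameter problem for abelian Cayley
digraphs, through its known connection with lattice coverings (\cite{df},
\cite{ffz}).

\begin{corollary}
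Let $G$ be a finite abelian group in which every element is a sum of at most $h$
terms from $\{g_1,\ldots,g_d\}$, repetitions being allowed. Then
$$|G|\leq\frac{(h+d)^d}{d!\,\theta_d}<\frac{e\,(h+d)^d}{(d+1)!}\,.$$
For $d=3$, we have $|G|\leq\frac{8}{81}(h+3)^3$.
\end{corollary}

Indeed, the kernel $\Lambda$ of the map $m\mapsto\sum m_ig_i$ from $\Z^d$ onto
$G$ is a lattice of determinant $|G|$. The integer part of any $x\in\R^d$ is
congruent modulo $\Lambda$ to some $m\geq0$ with $\sum m_i\leq h$. So the
translates by $\Lambda$ of $\{y\geq0:\,\sum y_i\leq h+d\}$ cover $\R^d$. Their
density is $(h+d)^d/(d!\,|G|)$, and Theorem 1 applies.

The counting bound of Wong and Coppersmith \cite{wc} has leading term $h^d/d!$
as $h\to\infty$. The groups obtained by Dougherty and Faber \cite{df} fall short
of it by a factor $d(\log d)^{{\rm O}(1)}$, and Corollary 1 shows that the
factor $d$ cannot be avoided. For $d=3$, the constant $8/81$ replaces the $3/25$
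of \cite{ffz}.

The second application is to the postage stamp problem. Let $M(h,k)$ be the
largest $M$ for which there are $k$ positive integers such that each of
$1,2,\ldots,M$ is a sum of at most $h$ of them, repetitions being allowed.
R{\o}dseth \cite{rod} proved that
$M(h,k)\leq(1-1/k)^{k-1}h^k/k!+{\rm O}(h^{k-1})$ for fixed $k$. Sharper results
are known for small $k$; the following gains a factor of more than $k/e$ in
general.

\begin{corollary}
For fixed $k\geq2$ and $h\to\infty$,
$$M(h,k)\leq\frac{h^k}{k\cdot k!}+{\rm O}(h^{k-1}).$$
\end{corollary}

Let $1=a_1<\cdots<a_k$ attain $M=M(h,k)$. We may assume that
$M\geq h^k/(k\cdot k!)$ and that $h$ is large. Then $a_k\leq M$, because $k-1$
integers have only ${\rm O}(h^{k-1})$ sums of at most $h$ terms. A
representation of $a_j-1$ shows that $a_j\leq ha_{j-1}+1$, whence
$a_{k-1}={\rm O}(h^{k-2})$. Since $a_k\geq M/h$, it follows that
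$ha_{k-1}={\rm O}(a_k)$.

Put $s=M/a_k\leq h$. Any representation of an integer in $(M-a_k,M]$ must
therefore use $a_k$ at least $s-{\rm O}(1)$ times. Hence every residue modulo
$a_k$ is a sum of at most $h-s+{\rm O}(1)$ terms from
$\{a_1,\ldots,a_{k-1}\}$. By Corollary 1 and the inequality of the means,
$$M=sa_k\leq\frac{s\,(h-s+{\rm O}(1))^{k-1}}{(k-1)!\,\theta_{k-1}}
\leq\frac{(k-1)^{k-1}}{k^k}\cdot\frac{(h+{\rm O}(1))^k}{(k-1)!\,\theta_{k-1}}.$$
Inserting $\theta_{k-1}\geq(k-1)^{k-1}/k^{k-2}$ proves Corollary 2.

\bigskip
There remains the logarithmic gap between Theorem 1 and the bound of Rogers. Our
proof of Theorem 2 stops at densities of order $d$, because there the error term
in (\ref{main}), which comes from letting the size of the simplex vary, overtakes
the main term. We have not been able to go further, but we expect that random
placement stays close to optimal up to complete coverage.

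\bigskip
\noindent{\bf Conjecture} {\it There is a constant $c>0$ such that
$\theta_d\geq c\,d\log d$ for all $d$.}

\begin{thebibliography}{99}
\bibitem{bmp} P. Brass, W. Moser and J. Pach, {\it Research Problems in Discrete
Geometry}, Springer, New York, 2005.

\bibitem{bc} B. Bukh and T.-W. Chao, Empty axis-parallel boxes, {\it Int. Math.
Res. Not.} (2022), 13811--13828.

\bibitem{cfr} H. S. M. Coxeter, L. Few and C. A. Rogers, Covering space with
equal spheres, {\it Mathematika} {\bf 6} (1959), 147--157.

\bibitem{df} R. Dougherty and V. Faber, The degree-diameter problem for several
varieties of Cayley graphs I: the abelian case, {\it SIAM J. Discrete Math.}
{\bf 17} (2004), 478--519.

\bibitem{epw} J. D. Esary, F. Proschan and D. W. Walkup, Association of random
variables, with applications, {\it Ann. Math. Statist.} {\bf 38} (1967),
1466--1474.

\bibitem{far} I. F\'ary, Sur la densit\'e des r\'eseaux de domaines convexes,
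{\it Bull. Soc. Math. France} {\bf 78} (1950), 152--161.

\bibitem{ffz} C. M. Fiduccia, R. W. Forcade and J. S. Zito, Geometry and diameter
bounds of directed Cayley graphs of abelian groups, {\it SIAM J. Discrete Math.}
{\bf 11} (1998), 157--167.

\bibitem{fxz} M. Fu, F. Xue and C. Zong, Lower bounds on lattice covering
densities of simplices, {\it SIAM J. Discrete Math.} {\bf 37} (2023).

\bibitem{gv} F. Gao and R. A. Vitale, Intrinsic volumes of the Brownian motion
body, {\it Discrete Comput. Geom.} {\bf 26} (2001), 41--50.

\bibitem{gri} P. Gritzmann, Lattice covering of space with symmetric convex
bodies, {\it Mathematika} {\bf 32} (1985), 311--315.

\bibitem{har} T. E. Harris, A lower bound for the critical probability in a
certain percolation process, {\it Proc. Cambridge Philos. Soc.} {\bf 56} (1960),
13--20.

\bibitem{jan} J. Januszewski, Covering the plane with translates of a triangle,
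{\it Discrete Comput. Geom.} {\bf 43} (2010), 167--178.

\bibitem{lfz} Y. Li, M. Fu and Y. Zhang, Lower bound on translative covering
density of tetrahedra, {\it Discrete Comput. Geom.} {\bf 72} (2024).

\bibitem{rod} {\O}. J. R{\o}dseth, An upper bound for the $h$-range of the
postage stamp problem, {\it Acta Arith.} {\bf 54} (1990), 301--306.

\bibitem{rog57} C. A. Rogers, A note on coverings, {\it Mathematika} {\bf 4}
(1957), 1--6.

\bibitem{rog64} C. A. Rogers, {\it Packing and Covering}, Cambridge University
Press, 1964.

\bibitem{wc} C. K. Wong and D. Coppersmith, A combinatorial problem related to
multimodule memory organizations, {\it J. Assoc. Comput. Mach.} {\bf 21} (1974),
392--402.

\bibitem{xz} F. Xue and C. Zong, On lattice coverings by simplices, {\it Adv.
Geom.} {\bf 18} (2018), 181--186.
\end{thebibliography}

\end{document}
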